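\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\def\EE{{\mathbb E}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\scrF{{\mathcal F}}
\def\scrH{{\mathcal H}}
\def\scrN{{\mathcal N}}
\def\scrP{{\mathcal P}}
\def\scrQ{{\mathcal Q}}
\def\scrR{{\mathcal R}}
\def\scrY{{\mathcal Y}}
\def\p{{\mathfrak p}}
\def\Var{\operatorname{Var}}

\begin{document}

\title{Poisson statistics for random polynomials modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a polynomial of fixed degree $d\geq 3$ whose coefficients are independent and uniformly distributed modulo one. It is proved that the points $P(1),\ldots,P(N)$ modulo one converge, on the scale of their mean spacing, to a Poisson process as $N\to\infty$ through a set of logarithmic density one. The spacing distribution therefore tends to the exponential law in measure along this set, and for almost every $P$ along a subsequence. The proof rests on a rigidity theorem for self-similar point processes in the plane which are invariant under cubic shears.
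\end{abstract}

\maketitle

\section{Introduction}

The fluctuations of the sequence $n^2x$ modulo one, for random $x$, are well understood when they are measured by a fixed test function $\psi$. Marklof \cite{almost}, \cite{holo} identified the limit law of
\[
\frac1{\sqrt N}\bigg(\sum_{n=1}^N\psi(n^2x)-N\int_0^1\psi(t)\,dt\bigg)
\]
with the value distribution of an almost modular function. The central conjecture on polynomial sequences concerns the opposite regime, where the test function has width $1/N$. On this scale a typical polynomial of degree at least two should be indistinguishable from a sample of independent points \cite{RS}, in line with the Berry--Tabor conjecture \cite{BT}.

In the present work we prove this for random polynomials of any degree $d\geq3$ and most $N$. Let $\xi_1\leq\ldots\leq\xi_N$ be the fractional parts of
\begin{equation}\label{poly}
\alpha_1n+\alpha_2n^2+\ldots+\alpha_dn^d\qquad(n=1,\ldots,N),
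\end{equation}
put $\xi_{N+1}=\xi_1+1$, and let
\[
\Sigma_N(s)=\frac1N\#\{j\leq N: N(\xi_{j+1}-\xi_j)\leq s\}.
\]
We will see in Sect.~\ref{secLimit} (Theorem \ref{main}) that there is a set $\scrN\subset\NN$ of logarithmic density one such that
\begin{equation}\label{gaps}
\lim_{N\to\infty,\;N\in\scrN}\ \int_{[0,1]^d}\sup_{s\geq0}\big|\Sigma_N(s)-(1-e^{-s})\big|\,d\alpha=0 .
\end{equation}
In particular, for almost every $\alpha$ the exponential law is attained along a subsequence, and is the only possible limit. The theorem does not cover $d=2$ or the monomials $\alpha n^d$, and we are not able to remove the exceptional set of $N$.

Earlier work proceeds through correlation functions. Rudnick and Sarnak \cite{RS} showed that $\alpha n^d$ has Poisson pair correlation for almost every $\alpha$. Rudnick, Sarnak and Zaharescu \cite{RSZ} obtained all correlations of $\alpha n^2$ along a subsequence, for very well approximable $\alpha$, which form a null set. Lutsko, Rome and Technau \cite{LRT} recently treated the $\ell$-point correlation of $\alpha n^d$ for almost every $\alpha$ when $d>(2\ell)^{4\ell}$; this gives the exponential law in the limit $d\to\infty$. For random quadratic polynomials the first four moments are Poisson \cite{Pel}, while high moments are not \cite{Sinai}. To our knowledge the exponential law has not previously been established in any fixed degree for a set of coefficients of positive measure, even along a subsequence.

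Our proof uses no correlation of order greater than four. Limits of the point sets $\{(n/N,N(P(n)+m))\}$ are invariant under polynomial shears, and logarithmic averaging in $N$ makes them self-similar. We show that these symmetries characterize the Poisson process (Theorem \ref{rigid}). For linear shears this is false: a random affine lattice is a counterexample, as it is for Davidson's conjecture on line processes \cite{Kall}.

Several ideas are borrowed. Lemma \ref{indep} is a form of the moment identities of Davidson and Krickeberg \cite{SG}. The zooming dynamics is Furstenberg's \cite{Furst08}, and the exponent in Sect.~\ref{secNear} is a slow entropy in the sense of \cite{KT}. The study of how nearby orbits separate follows Ratner \cite{Ratner}, and the final comparison of expansion and contraction is modelled on \cite{MT}. An appendix (Section \ref{app}) contains background on distal extensions and an entropy inequality.

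\section{Stationary weights}\label{secWeights}

Let $V$ be the space of real polynomials of degree at most three, with a Euclidean norm, and $B_R\subset V$ the ball of radius $R$ about $0$. An element $z\in V$ acts on the plane by
\[
T_z(x,y)=(x,y+z(x)).
\]
A {\em system} is a measure preserving action $(T_z)$ of $V$ on a standard probability space. The distal closure $\overline\scrF$ of a factor $\scrF$, and the notion of a closed factor, are recalled in the appendix. In a self-joining, a prime denotes the second copy.

An equivariant random signed measure $\alpha$ on the plane is {\em admissible} if it is supported in a bounded vertical strip, its restrictions $\alpha_x$ to vertical lines (the {\em fibres}) have uniformly bounded variation, and the conditional expectation of $|\alpha|$ given the invariant $\sigma$-algebra is at most a constant times Lebesgue measure. A {\em mark} is a function of $(\omega,p)$, $p\in\RR^2$, which is invariant under the diagonal action. An example is the fibre through $p$ of an admissible measure, recentred at $p$. Let $\nu$ be Lebesgue measure on $[0,1]\times\RR$.

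\begin{defn}
A {\em weight} is a positive admissible measure whose fibres have mass at most one, and whose conditional expectation given the invariant $\sigma$-algebra is $\nu$.
\end{defn}

Conditional expectations of weights on factors are again weights.

\begin{lem}\label{indep}
Let $\alpha_1,\ldots,\alpha_k$, $k\leq4$, be admissible measures in an ergodic system. On the set of $k$-tuples with distinct $x$-coordinates,
\[
\EE[\alpha_1\otimes\cdots\otimes\alpha_k]=\EE\alpha_1\otimes\cdots\otimes\EE\alpha_k .
\]
The same holds when the points carry marks.
\end{lem}

\begin{proof}
Multiplication by a bounded mark preserves admissibility, so it suffices to treat positive unmarked measures. By the ergodic theorem for vertical translations, the image of $R^{-1}\alpha_i$ under $(x,y)\mapsto(x,y/R)$ converges almost surely. The limit is $V$-invariant and hence equals $\EE\alpha_i$.

Let $g_i\geq0$ be continuous, with compact supports whose $x$-projections are disjoint. Let $\psi$ be a continuous, radially decreasing probability density on $V$ of compact support. The map $Z\mapsto(Z(x_i))_i$ is onto $\RR^k$. Hence, uniformly in $p_i=(x_i,y_i)$,
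\begin{equation}\label{twoscale}
\int\psi(Z)\prod_i g_i(T_{RZ}p_i)\,dZ=R^{-k}\bigg(\psi_x(y/R)\prod_i\int g_i(x_i,u)\,du+o(1)\bigg),
\end{equation}
where $\psi_x$ is the density of $(-Z(x_i))_i$. The left side vanishes unless $y=O(R)$. Now integrate against $\alpha_1\otimes\cdots\otimes\alpha_k$ and apply the ergodic theorem.
\end{proof}

Consider variables $\beta=\int g\,d\alpha$, where $g$ is a bounded function of $p$ and a mark, with compact support in $p$. Write $\beta_x$ for the contribution of the fibre over $x$, and put $\beta\diamond\gamma=\beta\gamma-\sum_x\beta_x\gamma_x$. For centred variables in an ergodic system, Lemma \ref{indep} gives the inner products
\begin{equation}\label{wick}
\begin{gathered}
\langle\beta,\gamma\rangle=\EE\sum_x\beta_x\gamma_x,\\
\langle\beta_1\diamond\beta_2,\beta_3\diamond\beta_4\rangle=\langle\beta_1,\beta_3\rangle\langle\beta_2,\beta_4\rangle+\langle\beta_1,\beta_4\rangle\langle\beta_2,\beta_3\rangle .
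\end{gathered}
\end{equation}
Let $\scrR\subset L^2$ be the closed span of the centred variables $\alpha(g)$, with $\alpha$ admissible and $g\in C_c(\RR^2)$. It is preserved by conditional expectations on factors, and $\diamond$ extends to it. Sorting fibres by $x$ defines a density, $\langle a,b\rangle=\int\langle a,b\rangle_x\,dx$.

A weight satisfies $\Var w(g)\leq\nu(g^2)$, has locally bounded fourth moments, and satisfies $\EE(w(B)-1)_+\leq\nu(B)^2$ for rectangles $B$. It follows that the laws of weights form a weakly compact set.

Fix smooth functions $f_1,f_2,\ldots$ with dense span in $C_c([0,1]\times\RR)$, such that $\nu(f_j^2)\leq1$, $\nu((\partial_yf_j)^2)\leq1$, and $f_1\neq0$ is independent of $x$. We identify $\alpha$ with the $\ell^2$-valued variable $\big(2^{-j}(\alpha(f_j)-\EE\alpha(f_j))\big)_j$ and write $\|\alpha\|$ for its $L^2$ norm. Let $f$ be a multiple of one of the $f_j$ with $0\leq f\leq\frac12$, and put
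\[
Q(w)=e^{-w(f)}\prod_x\big(1-w_x(f)\big)e^{w_x(f)}\in[0,1],\qquad\Psi(w)=\EE Q(w).
\]
For a point process, $\Psi(w)=\EE\prod_{p\in w}(1-f(p))$. Both $\Psi(w)$ and $\|w\|^2$ are continuous in the law of the weight $w$. Indeed, by Lemma \ref{indep}, $\Psi$ is the uniform limit of $\EE\prod_I(1-w(f1_{I\times\RR}))_+$ as the intervals $I$ run through finer and finer partitions.

\begin{lem}\label{taylor}
Let $w$ be a weight and $\scrY$ a factor of an ergodic system. Put $u=\EE[w|\scrY]$, $\Delta=w-u$ and $\beta=\int f\,(1-u_x(f))^{-1}d\Delta$. Then $\|Q(w)-Q(u)\|_2\ll\|\Delta\|$ and
\[
\Psi(w)-\Psi(u)=\tfrac12\EE\big[Q(u)\,\beta\diamond\beta\big]+O(\|\Delta\|^3),
\]
with constants depending only on $f$. The expectation vanishes if $\scrY$ is closed.
\end{lem}

\begin{proof}
Put $u_t=u+t\Delta$ and define $\gamma$ like $\beta$, with $u_t$ in place of $u$. The $k$th derivative of $Q(u_t)$ is $(-1)^kQ(u_t)e_k$, where
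\[
e_1=\gamma,\qquad e_2=\gamma\diamond\gamma,\qquad e_3=e_1e_2-2\sum_x\gamma_x^2(\gamma-\gamma_x).
\]
We have $\EE\sum\gamma_x^2\ll\|\Delta\|^2$ and $|\EE\gamma|\leq2\EE\sum|\Delta_x(f)|(u_t)_x(f)\ll\|\Delta\|$. Lemma \ref{indep} then gives $\EE e_1^2\ll\|\Delta\|^2$, and bounds both $\EE e_2^2$ and $\EE\sum\gamma_x^2(\gamma-\gamma_x)^2$ by $O(\|\Delta\|^4)$. So $\EE|e_3|\ll\|\Delta\|^3$. Since $\EE[\beta|\scrY]=0$, Taylor's formula gives the expansion. If $\scrY$ is closed, the relative square over $\scrY$ is ergodic, and there \eqref{wick} gives $\|\EE[\beta\diamond\beta|\scrY]\|_2^2=2\langle\beta,\beta'\rangle^2=0$.
\end{proof}

For $F\in L^2$ define an operator $A_F$ on $\scrR$ by $\langle A_Fa,b\rangle=\EE[F\,a\diamond b]$. By \eqref{wick} and Bessel's inequality, its Hilbert--Schmidt norm is at most $\sqrt2\|F\|_2$. In an ergodic extension, the new $A_F$ restricts to the old one.

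\begin{lem}\label{ranges}
Let $\scrF$ be a factor of an ergodic system. The ranges of the $A_F$, $F\in L^2(\scrF)$, span a dense subspace of $\scrR\cap L^2(\overline\scrF)$.
\end{lem}

\begin{proof}
If $\EE[a|\overline\scrF]=0$, then \eqref{wick} in the relative square gives $\EE[a\diamond b|\overline\scrF]=0$ for all $b$. So the ranges lie in $L^2(\overline\scrF)$.

Conversely, let $a\in\scrR\cap L^2(\overline\scrF)$ be orthogonal to them, and put $q=a\diamond a$. Then $\EE[q|\scrF]=0$. It suffices to show that this persists when $\scrF$ is replaced by an isometric extension $\scrF_1$; induction then gives $q=0$, and so $a=0$. By \eqref{wick}, $\EE qq'\geq0$ in every ergodic self-joining. Hence $\EE qq'=0$ in almost every ergodic component of the relative square over $\scrF$. The same is then true after weighting this joining by a function of the distance between the two fibre coordinates of $\scrF_1$. As the weight concentrates at distance zero, we obtain $\|\EE[q|\scrF_1]\|_2^2=0$.
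\end{proof}

Let $w$ be an ergodic weight and $(F_j)$ a dense sequence in the unit ball of $L^2(\sigma(w))$. The supremum of $\sum2^{-j}\|A_{F_j}\|_{\rm HS}^2$ over the ergodic distal extensions of $\sigma(w)$ is attained, at an ergodic joining of a maximizing sequence. By Lemma \ref{ranges}, the space $\scrR$ of this system does not grow in any further ergodic distal extension. The factor it generates will be called the {\em hull} of $w$. It is unique up to isomorphism, since every ergodic joining of two hulls over $w$ is a graph.

\begin{defn}
An ergodic weight $w$ is {\em isolated} if there is an $r>0$ such that every ergodic self-joining with $\|w'-w\|\leq r$ is distal over both marginals.
\end{defn}

\begin{lem}\label{group}
Let $w$ be isolated and $\Gamma$ the group of automorphisms of its hull which commute with $V$. Every ergodic self-joining of the hull with $\|w'-w\|\leq r$ is the graph of an element of $\Gamma$, and these elements form a compact neighbourhood of the identity.
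\end{lem}

\begin{proof}
The joining is distal over both hulls, so the two spaces $\scrR$ coincide, and it is a graph. Suppose a sequence of such graphs converges to a joining $\lambda$. For $a,b\in\scrR$, both $\EE ab'$ and $\EE(a\diamond a)(b'\diamond b')$ converge. By \eqref{wick}, the covariance of $a$ and $b'$ has zero variance over the ergodic components of $\lambda$. So almost all components satisfy $\|w'-w\|\leq r$ and are the graph of one and the same automorphism.
\end{proof}

\section{The limit theorem}\label{secLimit}

Add to \eqref{poly} a constant term $\alpha_0$, call the result $P(n)$, and let $(\alpha_0,\ldots,\alpha_d)$ be uniform in $[0,1]^{d+1}$. For real $N\geq1$ put
\[
\Xi_N=\sum_{1\leq n\leq N}\ \sum_{m\in\ZZ}\delta_{(n/N,\;N(P(n)+m))} .
\]

\begin{thm}\label{main}
Let $d\geq3$. There is a set $\scrN\subset\NN$ of logarithmic density one along which $\Xi_N$ converges in distribution to the Poisson process of intensity $\nu$. Along the same set \eqref{gaps} holds.
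\end{thm}

For a dyadic interval $J=[a,a+|J|)$, let $S_J\alpha$ be the image of $\alpha|_{J\times\RR}$ under $(x,y)\mapsto((x-a)/|J|,|J|y)$. This map normalizes $V$, so $S_J$ takes (ergodic) weights to (ergodic) weights. We call $w$ {\em self-similar} if $S_Jw$ has the law of $w$ when $J$ is a randomly chosen half of $[0,1)$.

\begin{thm}\label{rigid}
A self-similar weight which is a point process is the Poisson process of intensity $\nu$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Adding $z(n/N)/N$ to $P(n)$ preserves its law modulo one, so the law of $\Xi_N$ is $V$-invariant. The values $P(n)$ are pairwise independent and uniform modulo one. Hence the family $(\Xi_N)$ is tight, and each limit is a point process and a weight. The law of $P$ is also invariant under integer translations of $n$. So, for either half $J$, the laws of $S_J\Xi_{2N}$ and $\Xi_N$ are asymptotically equal.

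Choose $N\in[1,T]$ with density $dN/(N\log T)$, and take any weak limit of the distribution of the law of $\Xi_N$. Its barycentre is self-similar, and thus Poisson. The Poisson process is ergodic, so the limit is concentrated on it. Therefore every neighbourhood of the Poisson law contains the law of $\Xi_N$ for a set of $N$ of logarithmic density one. Rounding $N$ has no effect in the limit, and a diagonal argument gives $\scrN$.

Let $\Upsilon(\Xi)$ count the $y$-coordinates in $[0,1)$ which are followed by a gap of length at most $s$. Then $\Sigma_N(s)=N^{-1}\int_0^N\Upsilon(T_t\Xi_N)\,dt$. By stationarity,
\[
\EE|\Sigma_N(s)-1+e^{-s}|\leq\EE\bigg|\frac1L\int_0^L\Upsilon(T_t\Xi_N)\,dt-1+e^{-s}\bigg|+O(L/N).
\]
Let $N\to\infty$ in $\scrN$, using the bounded second moments, and then $L\to\infty$. The right side tends to zero, and monotonicity in $s$ gives \eqref{gaps}.
\end{proof}

The rest of the paper proves Theorem \ref{rigid} by contradiction. We replace a counterexample by an extremal one (Sect.~\ref{secExt}) and show that it is isolated (Sect.~\ref{secNear}). Nearby orbits then separate along a finite-dimensional space of polynomials (Sect.~\ref{secLin}). This forces $S_J$ to lower the entropy of large windows, which is incompatible with self-similarity (Sect.~\ref{secEnt}).

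\section{Extremal weights}\label{secExt}

Suppose Theorem \ref{rigid} is false. Then we can choose $f$, a sign and $\kappa>0$ such that
\[
\Phi(w)=\pm\big(\Psi(w)-e^{-\nu(f)}\big)-\kappa\|w\|^2
\]
has a positive maximum $\Phi^*$ over the self-similar weights. Let $\mathfrak m$ be the ergodic decomposition of a maximizer; it is a measure on the space of ergodic laws $\theta$. Let $J_i(x)$ be the dyadic interval of length $2^{-i}$ containing $x$. The map
\[
S(\theta,x)=(S_{J_1(x)}\theta,\ 2x\bmod1)
\]
preserves $\mathfrak m\times dx$. Passing to an ergodic component of the underlying Markov chain, we may assume that $S$ is ergodic. {\em From now on $w$ has law $\theta$, for a typical $\theta$.}

For every weight $u$ and bounded $g\geq0$ on $[0,1]$ we have
\begin{equation}\label{maximal}
\limsup_{n\to\infty}\int g(x)\,\frac1n\sum_{i<n}\big[\Phi(S_{J_i(x)}u)-\Phi(S_{J_i(x)}w)\big]\,dx\leq0 .
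\end{equation}
Indeed, the averages for $w$ tend to $\Phi^*$ by the ergodic theorem. The corresponding averages of the laws of $S_{J_i(x)}u$ have only self-similar limits, because $g$ is nearly constant on most short dyadic intervals.

If $\alpha$ is admissible, $\EE[\alpha\otimes\alpha]$ restricted to pairs $(x,y),(x,y+u)$ has the form $dx\,dy\,\pi_x(du)$, with $\pi_x$ of bounded variation. By \eqref{wick} and Lebesgue's differentiation theorem, the limit
\[
\delta_\alpha(x)=\lim_{i\to\infty}\|S_{J_i(x)}\alpha\|
\]
exists almost everywhere, and $\delta_\alpha(x)^2$ is a fixed multiple of $\pi_x(\RR)$. Thus $\delta_\alpha$ sees only the total masses of the fibres.

For a self-similar weight, $\int\pi_x\,dx$ is invariant under $u\mapsto u/2$ and so is concentrated at $0$. Hence each nonzero fibre of $w$ is a single atom. As $\Phi^*>0$, the $S$-invariant function $\delta_w$ is a positive constant. For any weight $u$ the Cauchy--Schwarz inequality bounds $\Var u(f_1)$ by a fixed multiple of $\int\delta_u^2$, with equality for $u=w$. By Pythagoras' theorem,
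\begin{equation}\label{mass}
\int_0^1\delta_{w-u}^2\,dx\ll\|w-u\|^2\qquad\text{if } u=\EE[w|\scrY].
\end{equation}

\begin{lem}\label{isol}
There is a closed factor $\scrH$ of an ergodic distal extension of $\sigma(w)$ such that $W=\EE[w|\scrH]$ is isolated and $\delta_{w-W}$ vanishes on a set of positive measure.
\end{lem}

\begin{proof}
Let $\Phi_n(u)$ and $\|u\|_n^2$ be the averages of $\Phi(S_{J_i(x)}u)$ and $\|S_{J_i(x)}u\|^2$ over $x$ and $i<n$. By Lemma \ref{taylor} there is an $r_n>0$ such that
\begin{equation}\label{gain}
\Phi_n(u_1)-\Phi_n(u_0)\geq\tfrac\kappa2\big(\|u_0\|_n^2-\|u_1\|_n^2\big)
\end{equation}
whenever $u_1$ is the conditional expectation of a weight $u_0$ on a closed factor and $\|u_0-u_1\|_n<r_n$.

Consider pairs $(\Omega,\scrH)$, with $\scrH$ a closed factor of an ergodic distal extension $\Omega$ of $\sigma(w)$, for which \eqref{gain} holds with $u_0=w$ and $u_1=W=\EE[w|\scrH]$. We start with $\Omega=\scrH=\sigma(w)$. Suppose some ergodic extension of $\Omega$ has a closed factor $\scrY$ with $0<\|W-\EE[W|\scrY]\|_n<r_n$. In this extension $W=\EE[w|\overline\scrH]$, by (D2) of the appendix. Project $W$ alternately on $\scrY$ and $\overline\scrH$. The step lengths do not increase, so each step satisfies \eqref{gain}. By von Neumann's theorem the limit is $\EE[w|\scrY\cap\overline\scrH]$. Thus $(\overline\Omega,\scrY\cap\overline\scrH)$ is a new pair, with smaller $\|W\|_n$.

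At limit ordinals take the inverse limit of the systems and the intersection of the closures of the factors. The process stops at a countable ordinal. The final $W$ is isolated, as one sees by taking $\scrY=\overline{\sigma(W')}$ in an ergodic self-joining of $\Omega$.

As $n\to\infty$, both $\Phi_n(w)$ and $\sup_u\Phi_n(u)$ tend to $\Phi^*$. So \eqref{gain} gives $\|w-W\|_n\to0$, and \eqref{mass}, applied to each $S_Jw$, gives $\int\delta^2\to0$ for $\delta=\delta_{w-W}$. On the other hand, by Lemma \ref{taylor},
\[
\liminf_{i\to\infty}\big[\Phi(S_{J_i(x)}W)-\Phi(S_{J_i(x)}w)\big]\geq\kappa\delta(x)^2-C\delta(x)^3 .
\]
By \eqref{maximal}, the set where $0<\delta<\kappa/2C$ is null. Hence $\delta$ vanishes on a set of positive measure when $n$ is large.
\end{proof}

\begin{lem}\label{finite}
Let $\scrY_k$ be increasing factors of an ergodic extension of $\sigma(w)$, and suppose $w_k=\EE[w|\scrY_k]$ tends to $w$. Then, for almost every $x$, $\delta_{w-w_k}(x)=0$ for all large $k$.
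\end{lem}

\begin{proof}
By \eqref{mass}, $\delta_k=\delta_{w-w_k}$ decreases to zero almost everywhere. Suppose all $\delta_k$ are positive on a set of positive measure. Given $m$, we can then find $m$ indices, relabelled $1,\ldots,m$, and a set $A$ of positive measure on which $\delta_1\leq1/m$, $\delta_{k+1}\leq\delta_k/m$, and $\delta_m$ is bounded below.

Let $x\in A$, let $J\ni x$ be short, and let $\beta_k$ be the variable of Lemma \ref{taylor} for $S_Jw$ and $\scrY_k$. For $k<l$,
\[
\langle\beta_k,\beta_l\rangle=\langle\beta_k-\EE[\beta_k|\scrY_l],\beta_l\rangle\ll\delta_l^2 .
\]
By \eqref{wick}, the vectors $\delta_k^{-2}\beta_k\diamond\beta_k$ are bounded, with mutual inner products $O(m^{-2})$. So their mean has norm $O(m^{-1/2})$. Apply Lemma \ref{taylor}, replacing $Q(S_Jw_k)$ by $Q(S_Jw)$ with an error $O(\delta_k^3)$. We obtain
\[
\frac1m\sum_k\delta_k^{-2}\big[\Phi(S_Jw_k)-\Phi(S_Jw)\big]\geq\kappa-O(m^{-1/2}).
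\]
For large $m$ this contradicts \eqref{maximal} with $g=\delta_k^{-2}1_A$.
\end{proof}

\section{Nearby orbits}\label{secNear}

Realize an ergodic system on a compact metric space. Fix a countable family of integrable functions which contains a dense set of continuous functions, the functions used below, and the squares of their differences from continuous approximants. By the ergodic theorem and Egorov's theorem there are increasing sets $\Omega_R$, with $\PP(\Omega_R)\to1$, on which the averages of each of these functions over $B_{R'}$, $R'\geq R$, converge uniformly as $R\to\infty$. Points of $\Omega_R$ are called {\em good}.

Let $R\to\infty$ along a sequence and let $\omega,\omega'\in\Omega_R$ depend on $R$. Along a subsequence, the image of $dZ$ under $Z\mapsto(Z,T_{RZ}\omega,T_{RZ}\omega')$ converges to a measure $dZ\otimes\lambda_Z$. Almost every $\lambda_Z$ is invariant and, by ergodicity, a self-joining. We call $(\lambda_Z)$ a {\em limit field}.

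\begin{lem}\label{match}
Let $\Pi_1,\Pi_2$ be admissible marked point processes with at most one point in each fibre. For each limit field there are measures $m_{x,Y}$, on quadruples consisting of two marks and two real numbers $a,b$, with the following property. For almost every $Z$, in almost every ergodic component of $\lambda_Z$, the pairs $(x,y)\in\Pi_1$, $(x,y')\in\Pi_2'$ have intensity $dx\,dy$ times the image of $m_{x,Z(x)}$ under
\[
(a,b)\mapsto y'-y=a+bZ'(x).
\]
\end{lem}

\begin{proof}
To each $(x,y)\in\Pi_1(\omega)$ attach the point $(x',y')\in\Pi_2(\omega')$ which minimizes $|a|+|b|$, where $a=y'-y$ and $b=R(x'-x)$. Regard $(a,b)$, compactified by one point, and the two old marks as a new mark. Along a subsequence, $R^{-1}$ times the counting measure of the marked points $(x,-y/R)$ converges to a measure $dx\,dY\,m_{x,Y}$. We retain the part where $(a,b)$ is finite.

Carry the new marks along when forming the limit field. By \eqref{twoscale} with $k=1$ and arbitrary $\psi$, their intensity at $Z$ is $dx\,dy\,m_{x,Z(x)}$. By \eqref{twoscale} with $k=2$, the intensity of pairs in distinct fibres is the square of this. Lemma \ref{indep} now shows that the intensity has zero variance over the ergodic components.

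A finite mark gives a pair with offset $a+bZ'(x)$. It remains to show that pairs with $|b|$ large contribute nothing. Consider a pair with $A\leq|b|\leq\eta R$. There is a $z$ of norm $O(R/A)$ with $z(x)=0$ and $z(x')=1$. Compare the set of $Z\in B_L$ for which $T_{RZ}$ moves both points into a fixed box with the set of $Z\in B_{L+1}$ for which it moves the first into the box and leaves an offset at most $A$. Translating by multiples of $z/R$, we see that the second set is larger by a factor $\gg A$. Its measure, summed over all such pairs, is asymptotically $O(1)+O_A(\eta)$, by Lemma \ref{indep} and since each fibre holds one point. Letting $\eta\to0$, we find that these pairs contribute $O(1/A)$.
\end{proof}

Up to an error of small variance, every $\alpha(g)$ is a sum over such a process: keep the fibres of variation at least $\tau$, and place each at its median. So for $a,b\in\scrR$ the density $\langle a,b'\rangle_x$ is the same in almost all components of $\lambda_Z$, and {\em depends on $Z$ only through the jet $(Z(x),Z'(x))$}. Since the jets at two distinct points are coordinates on $V$, this has two consequences.

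First, the functions
\begin{equation}\label{radon}
Z\mapsto\int g_x\big(Z(x),Z'(x)\big)\,dx,\qquad g \text{ locally bounded in } L^2,
\end{equation}
with $x$ ranging over a fixed bounded interval, form a relatively compact set in $L^2_{\rm loc}(V)$. This is velocity averaging \cite{GLPS}: a large frequency lies near the Fourier support of the integrand only for $x$ in a short interval.

Secondly, let $v$ be a weight, and let $e(Z)=\int e(Z,x)\,dx$ be the value of $\|v'-v\|^2$ under $\lambda_Z$. Note that $0\leq e(Z,x)\leq4$. Call $Z$ {\em $\tau$-spread} if no interval of length $2\tau$ carries more than a quarter of $e(Z)$. Then there is a $\gamma>0$, depending only on $\tau$, such that
\begin{equation}\label{reverse}
\int_{Z\in B_{1+\gamma},\ \tau\text{-spread}}e(Z)^2\,dZ\ll_\tau\bigg(\int_{B_1}e(Z)\,dZ\bigg)^2 .
\end{equation}
Indeed, if $\gamma$ is small and $Z\in B_{1+\gamma}$, then the jet of $Z$ at $x$ is attained in $B_{1-\gamma}$ for all $x$ outside an interval of length $\tau$. So $e(Z)^2\leq4\iint e(Z,x)e(Z,x')$, integrated over such $x,x'$ with $|x-x'|\geq\tau$. Integrating in $Z$, with the two jets as coordinates, gives \eqref{reverse}.

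For a vector $b$ with components in $\scrR$, let $d_R^b(\omega,\omega')$ be the root mean square of $|b(T_z\omega)-b(T_z\omega')|$ over $z\in B_R$.

\begin{lem}\label{cover}
Suppose that, in every ergodic self-joining with $\|v'-v\|\leq r$, the vector $b'$ is within $\delta$ of a fixed finite-dimensional space of vectors from the first copy of $\scrR$. Then for each $\epsilon>0$ there is an $M$ such that, for large $R$, every set of good points of $d_R^v$-diameter $\epsilon$ is a union of $M$ sets of $d^b_{(1+\gamma)R}$-diameter at most $C\epsilon^2+6\delta$. Here $C$ and $\gamma>0$ depend only on $r$ and $\|b\|$.
\end{lem}

\begin{proof}
Otherwise a diagonal argument gives a sequence $\omega$ and infinitely many sequences $\omega_i'$ near it which remain pairwise separated. Consider their limit fields with $\omega$. The $Z$ with $e(Z)>r^2$ are spread, so by \eqref{reverse} they occupy measure $O(\epsilon^4)$ in $B_{1+\gamma}$. For the other $Z$, the vector $b'$ is within $\delta$ of its projection on the given space. The coordinates of this projection have the form \eqref{radon}. So they are arbitrarily close in $L^2(B_{1+\gamma})$ for two of the indices $i$, a contradiction.
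\end{proof}

Let $N(R,\epsilon)$ be the least number of sets of $d_R^b$-diameter $\epsilon$ which cover measure $1-\epsilon$, and put
\[
h(b,\epsilon)=\limsup_{R\to\infty}\frac{\log N(R,\epsilon)}{\log R},\qquad h(b)=\sup_\epsilon h(b,\epsilon).
\]

\begin{lem}\label{self}
For almost every $\theta$, the weight $w$ is isolated, and $\sigma(w)$ is distal over every $\sigma(S_Jw)$. In particular $w$ and $S_Jw$ have the same hull.
\end{lem}

\begin{proof}
We need three properties of $h$.

(i) {\em If $W$ is isolated, then $h(W)<\infty$.} By Lemma \ref{group}, Lemma \ref{cover} applies on the hull with $v=b=W$, a fixed $r$, and $\delta=\epsilon^2$. Iteration at a fixed small $\epsilon$ gives polynomial growth. A further reduction of $\epsilon$ costs only a bounded factor.

(ii) {\em If $b$ has components in the space $\scrR$ of the hull of $w$, then $h(b)\leq h(w)$.} By Lemma \ref{ranges}, $b$ is approximated by finite sums $\sum A_{F_j}b_j$ with $F_j\in L^2(\sigma(w))$. If $\|w'-w\|$ is small in an ergodic self-joining, then $b'$ is close to $\sum A_{F_j}b_j'$. This lies in a fixed compact subset of the first copy of $\scrR$. So Lemma \ref{cover} applies for every $\delta>0$.

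(iii) {\em If, moreover, $h(w)<\infty$ and $b$ is measurable with respect to a closed factor $\scrY$, while $w$ is not, then $h(b)\leq h(w)-\frac12$.} Take $a=w(f_j)-\EE[w(f_j)|\scrY]\neq0$. In the relative square, $aa'=a\diamond a'+\sum a_xa_x'$. Each fibre contributes $O(1/R)$ to an average over $B_R$, so by \eqref{wick} the average of $aa'$ has mean square $O(1/R)$. Hence, after a set of small measure is discarded, every set of small $d_R^a$-diameter has conditional probability $O(R^{-1/2})$ given $\scrY$. By (ii), $R^{h(w)+o(1)}$ sets of small $d_R^{(a,b)}$-diameter cover most of the space. So the $d_R^b$-balls around most points have measure at least $R^{1/2-h(w)-o(1)}$, which proves (iii).

Now $h(S_Jw)\leq h(w)$, so by ergodicity $h(w)$ is almost surely a constant $h$. Take $W$ from Lemma \ref{isol}, and a typical $x$ with $\delta_{w-W}(x)=0$. For each $\epsilon$ we have $h(S_{J_i(x)}w,\epsilon)\leq h(W)$ for all large $i$. The ergodic theorem for $S$ gives $h\leq h(W)$, which is finite by (i). By (iii), $w$ is measurable with respect to $\overline{\sigma(W)}\subset\scrH$, so $W=w$. The second claim follows from (iii) and $h(S_Jw)=h$.
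\end{proof}

\section{Linearization}\label{secLin}

Let $\Gamma$ be the locally compact group of Lemma \ref{group}, $\Gamma^0$ its identity component, and $\Gamma_w$ the compact stabilizer of $w$. By the Gleason--Yamabe theorem \cite{MZ}, there is an open subgroup $\Gamma'\supset\Gamma_w$ with compact normal subgroups $\Gamma_k\downarrow\{1\}$ such that each $\Gamma'/\Gamma_k$ is a Lie group. We use the following fact twice. In a Lie group, a subgroup which contains a compact subgroup $H$ and lies in a sufficiently small neighbourhood of $H$ is equal to $H$. (Otherwise it contains a small $\exp X$ with $X$ transverse to $H$, whose powers escape.)

Let $w_k$ be the average of $w$ over $\Gamma_k$. By Lemma \ref{finite} we can fix $k$ so that $\delta_{w-w_k}=0$ on a set of positive measure, to which we restrict $x$. Let $\bar w=w_l$ with $l$ large. Its stabilizer $H$ satisfies
\begin{equation}\label{stab}
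\Gamma_w\subset H\subset\Gamma_w\Gamma_k .
\end{equation}
A {\em smoothing} is a weight $\int\rho(c)\,c\bar w\,dc$, where $\rho$ is a smooth $H$-bi-invariant probability density on $\Gamma'/\Gamma_l$ concentrated near $H$. If $\rho$ is sufficiently concentrated, its stabilizer is exactly $H$.

Fix one such smoothing $v$, close to $w$. It is a function of $w$, because the ergodic components of the relative square over $\sigma(w)$ are graphs of elements of $\Gamma_w$. By Lemma \ref{group}, the copies $v'$ close to $v$ in ergodic self-joinings form a neighbourhood of $v$ in the homogeneous manifold $\Gamma^0v$. Let $\p$ be its tangent space at $v$. For $X\in\p$, the derivative $Xu$ of any smoothing $u$ is admissible, and Taylor's formula holds uniformly in the variation norm of the fibres. We have $\|Xv\|\asymp|X|$. From now on $d_R=d_R^v$.

We need one more measure. Convolve each fibre of a second smoothing with a smooth probability density of compact support, and call the resulting function $\varphi$. Let $\chi$ be smooth, with $0\leq\chi(t)\leq t$, $\chi(t)=0$ for $t\leq\tau$, and $\chi(t)=t$ for $t\geq2\tau$. Let $\alpha$ be the sum of the fibres $\chi(\varphi(y))\,dy$. A fibre is {\em heavy} if $\sup\varphi\geq\tau$. Heavy fibres have finite intensity, and on them $\|\partial_y\varphi\|_2$ is bounded below. As $\rho$ concentrates and $\tau\to0$, the fibre masses of $\alpha$ converge in mean square to those of $\bar w$. That is, $\int\delta_{\alpha-\bar w}^2\to0$.

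We make these choices measurably in $\theta$, by the Jankov--von Neumann theorem. We may therefore pass to sets of $(\theta,x)$ of positive measure on which constants and moduli of continuity are uniform. For $J=J_t(x)$, let $v^*$ be the weight $v$ belonging to $S_Jw$. By Lemma \ref{self} it lives on the same hull, and the same group $\Gamma$ acts on it.

\begin{lem}\label{lip}
One can choose $\alpha$, a set $G$ of positive measure, and $t_0$, so that the following holds whenever $(\theta,x)$ and $S^t(\theta,x)$ lie in $G$ and $t\geq t_0$. The group $H$ fixes $v^*$, and, uniformly in $t$,
\[
\|Xv^*\|\ll\|S_JX\alpha\|\ll|X|\qquad(X\in\p).
\]
\end{lem}

\begin{proof}
Start with a set on which $\dim\p$ is constant and the constants for $v$ are uniform. Let $\eta$ be small in terms of these. By the choice of $\alpha$ and Egorov's theorem, we can arrange that $\|S_J(w-\alpha)\|\leq\eta$ and $\|S_J(w-w_k)\|\leq\eta$ on a subset $G$, for $t\geq t_0$.

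By compactness, an element of $\Gamma$ which moves $S_Jw$ little also moves $v^*$ little. This applies to all of $\Gamma_k$. Since $\Gamma^0$ normalizes $\Gamma_k$, the group $\Gamma_k$ acts on the manifold $\Gamma^0v^*$ by isometries of uniformly small displacement. The isometry group has no small subgroups, so this action is trivial. By \eqref{stab}, $H$ fixes $v^*$. Thus $cv\mapsto cv^*$ is an equivariant surjection between manifolds of equal dimension, and hence a local diffeomorphism.

We can therefore represent $X$ by a one-parameter subgroup $c_s$ of $\Gamma$ taken from a fixed complement to the stabilizer of $v^*$. At some time $s\ll1/\|Xv^*\|$, it has moved $v^*$, and hence $S_Jw$, by a definite amount. But $\|S_J(c_sw-w)\|\leq2\eta+s\|S_JX\alpha\|$. This gives the first inequality. The second follows from the bound on the variation of the fibres.
\end{proof}

Let $E$ be the space of polynomial maps $U:V\to\p$ of degree at most $\dim\p$ with the following property. On almost every heavy fibre, with $Y=Z(x)$ and $Y'=Z'(x)$,
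\begin{equation}\label{shape}
U(Z)\varphi=A(Y)+\big(a(Y)+b(Y)Y'\big)\partial_y\varphi ,
\end{equation}
where $a,b$ are real polynomials and $A$ is a polynomial whose values are orthogonal to $\partial_y\varphi$ in $L^2(dy)$. Their coefficients depend on the fibre but are uniformly $O(|U|)$, those of $A$ in $L^1(dy)$. The space $E$ is invariant under translations of $Z$.

\begin{lem}\label{modes}
Let $\Lambda\geq1$ and $\eta>0$. Let $\rho$ be sufficiently small, and then $R$ sufficiently large. If $\omega,\omega'$ are good and $d_R(\omega,\omega')\leq\rho$, there is a $U\in E$ with $|U|\ll\rho$ such that
\[
v(T_{RZ}\omega')-\big(v+U(Z)v\big)(T_{RZ}\omega)
\]
has root mean square at most $\eta\rho$ over $Z\in B_\Lambda$. For a fixed $t$ as in Lemma \ref{lip}, the same $U$ serves for $v^*$.
\end{lem}

\begin{proof}
It suffices to consider a sequence of limit fields with $\int_{B_1}e\ll\rho^2$ and $\rho\to0$. Where $e(Z)$ is below a fixed threshold, $\lambda_Z$ is a graph and $v'=v+X(Z)v+O(|X(Z)|^2)$ with $X(Z)\in\p$. There $e(Z,x)\ll|X(Z)|^2\ll e(Z)$. Elsewhere put $X(Z)=0$. Every $Z$ is thus spread, with a fixed parameter, and iteration of \eqref{reverse} gives $\int_{B_\Lambda}e^2\ll_\Lambda\rho^4$. So the quadratic terms, and the $Z$ above the threshold, contribute $O_\Lambda(\rho^2)$ in $L^2$.

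Up to this error, $X(Z)$ is determined by the inner products of $v'-v$ with $\p v$. These have the form \eqref{radon}, with $g\ll e(Z,x)^{1/2}$. Hence a subsequence of $X/\rho$ converges in $L^2_{\rm loc}$ to some $U$. We show that $U\in E$.

Let $\p_x$ be the null space of the form $\langle Xv,Xv\rangle_x$, and $q_x(u)=(u-x)^3$. The jet of $q_x$ at $x$ vanishes, so the distributional derivative $\partial_{q_x}U$ takes values in $\p_x$. With $m=\dim\p$, we have $\bigcap_i\p_{x_i}=0$ for a set of $(x_1,\ldots,x_m)$ of positive measure. For these, $\partial_{q_{x_1}}\cdots\partial_{q_{x_m}}U=0$. This identity is polynomial in the $x_i$, and the $q_x$ span $V$. So $U$ is a polynomial of degree less than $m$.

Finally, apply Lemma \ref{match} to the fibres with $\sup\varphi>\tau/2$, marked by $\varphi$ and its derivatives along $\p$. As $Z$ moves in a hyperplane $Z(x)=Y$, the partner $\varphi'=\varphi+X(Z)\varphi+O(|X(Z)|^2)$ of a heavy fibre changes only by a vertical translation, which is affine in $Z'(x)$. Dividing by $\rho$ and passing to the limit gives \eqref{shape}.
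\end{proof}

In particular, shrinking $G$ if necessary, we have a constant $M$ with the following {\em doubling property}. For all small $\epsilon$ and then large $R$, every set of good points of $d_R$-diameter $\epsilon$ is a union of $M$ sets of $d_{2R}$-diameter $\epsilon/2$.

Now fix $(\theta,x_0)\in G$ and put $\ell(x)=(x-x_0)^3$. The derivative $D=\partial_\ell$ is a nilpotent operator on $E$. Choose a Jordan basis. Say that a basis vector has {\em type $(i,j)$} if it is $D^i$ of the first vector of a block of size $i+j+1$. We shrink $G$ so that these bases are uniformly well conditioned.

\begin{lem}\label{thin}
Let $t$ be as in Lemma \ref{lip}, $K=2^t$ and $J=J_t(x_0)$. Suppose $|Z|\ll K$ and $|Z'|\ll K^2$ on $J$. If $U$ has type $(i,j)$, then
\[
\|U(Z)v^*\|\ll K^{2j-2i}.
\]
The generator $\partial_y\in\p$ of vertical translation satisfies $\|\partial_yv^*\|\ll K^{-1}$.
\end{lem}

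\begin{proof}
We have $U(Z)\alpha=\chi'(\varphi)A+(a+bY')\partial_y\chi(\varphi)$ on each heavy fibre. Lemma \ref{lip} and an integration by parts give
\begin{equation}\label{size}
\|U(Z)v^*\|\ll\sup\big(\|A(Y)\|_1+K^{-1}|a(Y)+b(Y)Y'|\big),
\end{equation}
the supremum being over the heavy fibres above $J$. This proves the second claim.

On a fibre, $D$ acts as $\ell(x)\partial_Y+\ell'(x)\partial_{Y'}$. Hence
\[
D^i(A,a,b)=\big(\ell^iA^{(i)},\ \ell^ia^{(i)}+i\ell^{i-1}\ell'b^{(i-1)},\ \ell^ib^{(i)}\big).
\]
On $J$ we have $\ell\ll K^{-3}$ and $\ell'\ll K^{-2}$. So for type $(i,j)$, the coefficients of $A$ and $b$ are $O(K^{-3i})$, and those of $a$ are $O(K^{1-3i})$. The equation $D^{j+1}U=0$ gives $\deg A\leq j$, $\deg b\leq j$ and $\deg a\leq j+1$. Thus \eqref{size} is $O(K^{j+1-3i})$, which suffices if $i+j\geq1$. If $i=j=0$, then $b=-\ell a'/\ell'\ll K^{-1}$, and \eqref{size} is $O(1)$.
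\end{proof}

\section{Entropy}\label{secEnt}

Let $\PP$ be the law $\theta$, and define
\[
I(\omega;R,\epsilon)=-\log\PP\{\omega':d_R(\omega,\omega')\leq\epsilon\},\qquad
H_R(\omega)=\frac1L\sum_{l=1}^LI(\omega;R,2^{-l}\epsilon_0).
\]
These are functions of $w$. Extend $S$ to the triples $(\theta,w,x)$ by $w\mapsto S_{J_1(x)}w$. It still preserves the probability measure, and $H_R\geq0$ is a function on this space.

For variables $F_R$, write $F_R\preceq c$ if there is a uniformly integrable family $\tilde F_R$ with $\PP(F_R>\tilde F_R)\to0$ and $\limsup\EE\tilde F_R\leq c$ as $R\to\infty$. Such relations can be added. We use two elementary facts.

(E1) Let $B_1(\omega)$ and $B_2(\omega)$ be the balls of two symmetric relations. Suppose each $B_1(\omega)$ is a union of $M$ sets, within each of which all points are $B_2$-related. Then, by Fubini's theorem,
\[
\EE\big[\PP(B_1(\omega)\cap A)/\PP(B_2(\omega))\big]\leq M\,\PP(A)
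\]
for every event $A$. Thus covering bounds give bounds, with exponential tails, for differences of information functions. Covering bounds for the good points suffice: taking $\omega$ good and $A$ the complement of $\Omega_R$, we see that most balls consist mostly of good points.

(E2) Let $T$ preserve $\PP$; it may depend on $R$. Suppose $F_R-F_R\circ T^{-1}$ agrees with a uniformly integrable family outside sets of measure $o(1)$. Then $F_R\circ T+F_R\circ T^{-1}-2F_R\preceq0$.

\begin{lem}\label{drift}
Let $(\theta,x_0)$ and $t$ be as in Lemma \ref{lip}. There is a constant $C$, independent of these, such that for all $L$ and all small $\epsilon_0$
\begin{equation}\label{crude}
H_R\circ S^t-H_R\preceq Ct,
\end{equation}
with a majorant which exceeds $Ct$ by a variable with uniform exponential tails. If $L$ is large enough and then $\epsilon_0$ small enough, depending on $(\theta,x_0,t)$, then
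\begin{equation}\label{sharp}
H_R\circ S^t-H_R\preceq C-t\log2 .
\end{equation}
\end{lem}

\begin{proof}
Put $K=2^t$, and let $d_R^*$, $I^*$ be the distance and information for $S_Jw$. The window defining $d_R^*$ is $R$ times an ellipsoid in $B_{CK^4}$. Its elements satisfy the hypothesis of Lemma \ref{thin}. By Lemma \ref{lip}, $\|v^{*\prime}-v^*\|\ll\|v'-v\|$ in every ergodic self-joining. So $d_R^*\leq K^Cd_{CK^4R}+o(1)$ on good points. Now \eqref{crude} follows from $O(t)$ applications of the doubling property and (E1).

For \eqref{sharp}, put $s=K^4$. Identify each Jordan block with an irreducible representation of ${\rm SL}(2,\RR)$ in which $D$ generates the unipotent subgroup, and give it an ${\rm SO}(2)$-invariant norm. The norms $|U|_\pm=|e^{\pm sD}U|$ correspond to the points $\pm s+\sqrt{-1}$ of the hyperbolic plane. Their geometric mean $|\cdot|_0$ corresponds to the midpoint, which lies on the imaginary axis at height $\sqrt{1+s^2}$. Hence $|\cdot|_0$ is diagonal in the Jordan basis, and a vector of type $(i,j)$ has norm $\asymp K^{2j-2i}$. By Lemma \ref{thin},
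\begin{equation}\label{mid}
\|U(Z)v^*\|\ll|U|_0
\end{equation}
on the ellipsoid. Moreover $|\partial_y|_0\gg1$. Indeed, the constant map $\partial_y$ is not in the image of $D$, because in \eqref{shape} the elements of this image tend to zero as $x\to x_0$. (We take $G$ so that this bound is uniform.)

Partition the good points into the Voronoi cells $\scrQ$ of a maximal $\rho$-separated set for $d_R$, where $\rho$ is $\epsilon_0$ times a large constant depending on $K$. Lemma \ref{modes}, with $\Lambda$ large, gives each point a coordinate $U\in E$ relative to the centre of its cell. If $\epsilon_0$ is small, the errors are negligible at all the resolutions $\epsilon=2^{-l}\epsilon_0$, in all three norms. Take a basis of $E$ which diagonalizes $|\cdot|_+$ and $|\cdot|_-$, and so also $|\cdot|_0$. Refine $\scrQ$ by dyadic boxes whose sides have length $\asymp\epsilon$ in the respective norm. Call the resulting partitions $\scrP_+,\scrP_-,\scrP_0$, and their information functions $I_+,I_-,I_0$.

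A ball of radius $\epsilon$ for the translated window $\pm sR\ell+B_R$ meets $O(1)$ cells of $\scrQ$, and hence $O(1)$ cells of $\scrP_\pm$. By (E1), $I_\pm-I\circ T_{\pm sR\ell}\preceq C$. By (E2),
\[
I_++I_--2I\preceq C .
\]
Lemma \ref{convex} of the appendix, applied in each cell of $\scrQ$, shows that for large $L$
\[
\frac1L\sum_{l=1}^L(2I_0-I_+-I_-)\preceq C .
\]

By \eqref{mid}, the cells of $\scrP_0$ have $d_R^*$-diameter $O(\epsilon)$. Consider the vertical translates $T_u\omega$ with $u=C_1n\epsilon$, $|n|\leq K$, where $C_1$ is a large constant. With probability tending to one, they lie in distinct cells of $\scrP_0$, since $|\partial_y|_0\gg1$. By Lemma \ref{thin} they are all within $d_R^*$-distance $O(\epsilon)$ of $\omega$. The inequality of arithmetic and geometric means gives
\[
I^*(\omega;R,C\epsilon)\leq\frac1{2K+1}\sum_uI_0(T_u\omega)-\log K .
\]
By (E2) and the doubling property for $S_Jw$, it follows that $I^*-I_0\preceq C-\log K$. Averaging over $l$ and combining the three relations gives \eqref{sharp}.
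\end{proof}

A negative mean drift is not yet a contradiction, since it could be offset by rare large increases. The next lemma excludes these. Its constant $C$ is independent of $\eta$.

\begin{lem}\label{cross}
Fix $L$ and $\epsilon_0$. For each $\eta>0$ there are a constant $C_\eta$ and, for large $R$, a set $A_R$ of triples over $G$, of relative measure at least $1-\eta$, such that
\[
H_R(S^t\xi)\leq H_R(\xi)+Ct+C_\eta\qquad\text{whenever } t\geq1\text{ and }\xi,\,S^t\xi\in A_R .
\]
\end{lem}

\begin{proof}
We discard finitely many sets of small measure, without further comment. Let $w^\tau$ be the sum of the atoms of $w$, with each mass $m$ replaced by $(m-\tau)_+$. Then $\|w-w^\tau\|\to0$ as $\tau\to0$.

{\em The endpoint.} Since $v$ is a function of $w$, there are $\tau$, $\eta_1$ and $r_0$ with the following property for $r\geq r_0$. If two points of $\Omega_{r_0}$ have measures $w^\tau$ at mean distance at most $\eta_1$ over $B_r$, in a bounded metric for the vague topology, then their $d_r$-distance is at most $\epsilon_0$. This follows by passing to a limit field. Next, the doubling property, (E1) and Markov's inequality give
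\begin{equation}\label{regrow}
H_R(\omega)\leq-\log\PP\{\omega'\in\Omega_{r_0}:d_r(\omega,\omega')\leq\epsilon_0\}+Ct+C_\eta
\end{equation}
simultaneously for all $r=2^{-t}R\geq r_0$; an extra factor $2^t$ makes the exceptional probabilities summable. For $r\asymp r_0$ the first term on the right is bounded. This proves the lemma when $2^{-t}R<r_0$.

{\em The starting point.} By Lemmas \ref{group} and \ref{cover}, each $d_R$-ball of radius $\epsilon_0$ is covered by boundedly many sets of any prescribed small $d^w_{CR}$-diameter. Take a partition of the good points into sets of this diameter, boundedly many of which meet each ball. By (E1), the cell containing $\omega$ has measure at least $e^{-H_R(\omega)-C_\eta}$.

Choose a centre in each cell, and let $\eta_2$ be very small. If the diameter is small enough, the pairing in the proof of Lemma \ref{match} transports $w^\tau(\omega)$, in the region $|y|\ll R$, to the corresponding measure of the centre. It moves points by at most $\eta_2/R$ horizontally and $\eta_2$ vertically, and leaves a defect of total mass at most $\eta_2R$. Call $\omega$ {\em regular at $x$} if the defect over the triple of $J$ is at most $\eta_2^{1/2}|J|R$ for every dyadic $J\ni x$. By the maximal inequality, this fails only for a set of $x$ of measure $O(\eta_2^{1/2})$.

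Fix $(\theta,x)$ and $t$, and put $J=J_t(x)$, $r=|J|R\geq r_0$. Call $\omega$ {\em usable} if it is regular at $x$ and its image under $S_J$ lies in $\Omega_{r_0}$. After $S_J$ is applied, the horizontal error above is $\eta_2/r$. So any two usable points of one cell have images at $d_r$-distance at most $\epsilon_0$. The usable points in cells where they form a proportion less than $\eta_22^{-t}$ have total measure at most $\eta_22^{-t}$. We discard these, for every $t$. For the remaining points, the probability in \eqref{regrow} at the endpoint is at least $\eta_22^{-t}e^{-H_R(\xi)-C_\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\hat S=S^t$ be a high power of the first return map to $G$. The time $t=t(\theta,x)$ is integrable, and we may assume that $t\geq t_0$ and $t\log2\geq C+2$. Choose $L$ and $\epsilon_0$ so that \eqref{sharp} holds outside a subset of $G$ on which the integral of $t$ is small. Integrating over $G$, with \eqref{crude} as majorant, we obtain
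\[
H_R\circ\hat S-H_R\preceq-1 .
\]
Let $\tilde F_R$ be the uniformly integrable majorant. Call a step of $\hat S$ {\em bad} if the increment of $H_R$ exceeds $\tilde F_R$. Bad steps have probability $o(1)$ as $R\to\infty$.

Cut each orbit of $\hat S$ at its visits to $A_R$. The orbits which never visit $A_R$ have measure at most $\eta$ and are ignored. On a segment without bad steps, bound the increment of $H_R$ by the sum of $\tilde F_R$. On the other segments use Lemma \ref{cross}. These segments have mean frequency $o(1)$, and occupy a mean proportion at most $\eta+o(1)$ of the steps. By the ergodic theorem, the mean growth rate of $H_R$ per step is at most
\[
-1+o(1)\,C_\eta+\sup_A\int_A\big(Ct+|\tilde F_R|\big)+o(1),
\]
where $A$ runs over the sets of measure at most $2\eta+o(1)$. This is negative if $\eta$ is small and $R$ is large. But $H_R\geq0$, which is a contradiction.
\end{proof}

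\section{Appendix: Distal extensions and an entropy inequality}\label{app}

The following facts on ergodic actions are due to Furstenberg \cite{Furst77} and Zimmer \cite{Zimmer}; see also \cite[Chaps.~9, 10]{Glasner}. An {\em isometric} extension is a skew product whose fibre is a homogeneous space of a compact group. A {\em distal} extension is a countable tower of isometric extensions and inverse limits. Compositions, intermediate factors and ergodic joinings over the base of distal extensions are distal.

\begin{itemize}
\item[(D1)] Every factor $\scrF$ of an ergodic system has a largest distal extension $\overline\scrF$ inside the system, and $\overline\scrF$ increases with $\scrF$. We call $\scrF$ {\em closed} if $\overline\scrF=\scrF$. This holds exactly when the relative square (the relatively independent self-joining) over $\scrF$ is ergodic. Intersections of closed factors are closed.
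\item[(D2)] If $\scrF$ is closed in $\Omega$, then in any ergodic extension of $\Omega$ the factors $\Omega$ and $\overline\scrF$ are conditionally independent given $\scrF$.
\end{itemize}

The last lemma is an approximate form of the discrete midpoint convexity of submodular functions \cite{Murota}. For a compactly supported probability measure on $\RR^m$ and $u\in\ZZ^m$, let $H(u)$ be the entropy of the partition into dyadic boxes with sides $2^{-u_i}$. Write $u+l$ for $u+(l,\ldots,l)$, and put $\bar H(u)=L^{-1}\sum_{l=1}^LH(u+l)$.

\begin{lem}\label{convex}
We have
\[
2\bar H\big(\lfloor(u+v)/2\rfloor\big)\leq\bar H(u)+\bar H(v)+O(m)+O_{m,u-v}(1/L).
\]
\end{lem}

\begin{proof}
The function $H$ is submodular, and changes by at most $\log2$ when one coordinate changes by one. By telescoping, the difference $\bar H(v+n)-\bar H(v)$ changes by $O(1/L)$ when $n$ is bounded and $v$ moves by a bounded amount.

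Put $n=\max_i(u_i-v_i)-1$, $u'=u\wedge(v+n)$ and $v'=(u-n)\vee v$. Then $u'+v'=u+v$, and submodularity gives $\bar H(u')+\bar H(v'+n)\leq\bar H(u)+\bar H(v+n)$. Hence
\[
\bar H(u')+\bar H(v')\leq\bar H(u)+\bar H(v)+O(1/L).
\]
This step lowers the largest coordinates of $u-v$ by two. Repeat it until all coordinates of $u-v$ agree to within two. Then, at a cost $O(m)$, the two vectors differ by a multiple of $(2,\ldots,2)$, and the telescoping remark gives the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} M.V. Berry and M. Tabor, Level clustering in the regular spectrum, {\em Proc. Roy. Soc. London Ser. A} {\bf 356} (1977) 375--394.

\bibitem{Furst77} H. Furstenberg, Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions, {\em J. Analyse Math.} {\bf 31} (1977) 204--256.

\bibitem{Furst08} H. Furstenberg, Ergodic fractal measures and dimension conservation, {\em Ergodic Theory Dynam. Systems} {\bf 28} (2008) 405--422.

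\bibitem{Glasner} E. Glasner, {\em Ergodic Theory via Joinings}, Amer. Math. Soc., 2003.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, {\em J. Funct. Anal.} {\bf 76} (1988) 110--125.

\bibitem{SG} E.F. Harding and D.G. Kendall (eds.), {\em Stochastic Geometry}, Wiley, 1974; articles by R. Davidson and K. Krickeberg.

\bibitem{Kall} O. Kallenberg, A counterexample to R. Davidson's conjecture on line processes, {\em Math. Proc. Cambridge Philos. Soc.} {\bf 82} (1977) 301--307.

\bibitem{KT} A. Katok and J.-P. Thouvenot, Slow entropy type invariants and smooth realization of commuting measure-preserving transformations, {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 33} (1997) 323--338.

\bibitem{LRT} C. Lutsko, N. Rome and N. Technau, Poissonian correlations of $\alpha n^d$ mod $1$, arXiv:2605.06974.

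\bibitem{MT} G.A. Margulis and G.M. Tomanov, Invariant measures for actions of unipotent groups over local fields on homogeneous spaces, {\em Invent. Math.} {\bf 116} (1994) 347--392.

\bibitem{almost} J. Marklof, Almost modular functions and the distribution of $n^2x$ modulo one, {\em Int. Math. Res. Not.} {\bf 39} (2003) 2131--2151.

\bibitem{holo} J. Marklof, Holomorphic almost modular forms, {\em Bull. London Math. Soc.} {\bf 36} (2004) 647--655.

\bibitem{MZ} D. Montgomery and L. Zippin, {\em Topological Transformation Groups}, Interscience, 1955.

\bibitem{Murota} K. Murota, {\em Discrete Convex Analysis}, SIAM, 2003.

\bibitem{Pel} A. Pellegrinotti, Evidence for the Poisson distribution for quasi-energies in the quantum kicked-rotator model, {\em J. Statist. Phys.} {\bf 53} (1988) 1327--1336.

\bibitem{Ratner} M. Ratner, Horocycle flows, joinings and rigidity of products, {\em Ann. of Math.} {\bf 118} (1983) 277--313.

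\bibitem{RS} Z. Rudnick and P. Sarnak, The pair correlation function of fractional parts of polynomials, {\em Comm. Math. Phys.} {\bf 194} (1998) 61--70.

\bibitem{RSZ} Z. Rudnick, P. Sarnak and A. Zaharescu, The distribution of spacings between the fractional parts of $n^2\alpha$, {\em Invent. Math.} {\bf 145} (2001) 37--57.

\bibitem{Sinai} Ya.G. Sinai, The absence of the Poisson distribution for spacings between quasi-energies in the quantum kicked-rotator model, {\em Physica D} {\bf 33} (1988) 314--316.

\bibitem{Zimmer} R.J. Zimmer, Extensions of ergodic group actions; Ergodic actions with generalized discrete spectrum, {\em Illinois J. Math.} {\bf 20} (1976) 373--409; 555--588.

\end{thebibliography}

\end{document}
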